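\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Hb}{\mathbf H}
\newcommand{\Kb}{\mathbf K}
\newcommand{\Rb}{\mathbf R}
\newcommand{\Gb}{\mathbf G}
\newcommand{\hb}{\mathbf h}
\newcommand{\SF}{\mathfrak S}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharpness of the trace class condition]{The trace class condition on the resolvent difference is sharp for Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

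\begin{abstract}
Let $\Ab_0=-\Delta+V_0$ in $\R^N$ have an arbitrary bounded potential, and let $\Ab=\Ab_0+V$, where $|V(X)|\le w(|X|)$ and $w$ is nonincreasing. If $w(|X|)$ is integrable, the difference of suitable powers of the resolvents is trace class, and the absolutely continuous spectrum is preserved. For $N\ge2$ we prove the converse: under every nonintegrable $w$ there is a perturbation which removes an interval of absolutely continuous spectrum of some $\Ab_0$. This confirms a conjecture of Yafaev, with the exact threshold. For $N=1$ we disprove the conjecture of Kiselev, Last and Simon on $L_2$ perturbations. In every dimension it follows that the trace class cannot be replaced by any larger symmetrically normed ideal. The perturbation may also be taken to be a singular measure.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Trace class perturbations}
Let $\Ab_0=-\Delta+V_0$ be a Schr\"odinger operator in $L_2(\R^N)$ with a bounded real potential, and let $\Ab=\Ab_0+V$ be its perturbation. For large $b>0$ and an integer $m\ge1$, consider the operator
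\begin{equation}\label{Rm}
\Rb_m=(\Ab_0+b)^{-m}-(\Ab+b)^{-m}.
\end{equation}
If $\Rb_m$ is trace class, the wave operators $W_\pm(\Ab,\Ab_0)$ exist and are complete, so the absolutely continuous (a.c.) parts of the two operators are unitarily equivalent; see \cite[Sect.~XI.3]{RS}. No spectral information about $\Ab_0$ is needed. This has been the main reason for studying the singular numbers of resolvent differences since the paper \cite{Bir} by M.~Birman. For compactly supported perturbations, including singular measures, such estimates were obtained by G.~Rozenblum in \cite{Roz}. That paper ends with the trace class property of \eqref{Rm}, and it leaves aside the behavior of the perturbation at infinity.

Suppose that
\begin{equation}\label{decay}
|V(X)|\le C(1+|X|)^{-\rho}.
\end{equation}
Then $\Rb_m$ is trace class for $\rho>N$ and large $m$. For abstract operators the trace class condition cannot be weakened, by the theorem of Weyl, von Neumann and Kuroda \cite{Kur}. However, the perturbations in that theorem are nonlocal, and for potentials much less is often enough. If $V_0=0$, the condition $\rho>1$ suffices in every dimension \cite{Ag}. If $N=1$, the a.c.\ spectrum survives all perturbations $V\in L_2$, for $V_0=0$ \cite{DK} and for periodic $V_0$ \cite{Kil}; see also \cite{CK}. (B.~Simon's multidimensional $L_2$ conjecture, which concerns $V_0=0$ and long range $V$, was recently disproved in \cite{BY}.)

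Two questions ask what remains true for a general $V_0$. D.~Yafaev \cite{Yaf} asked whether, for $N\ge2$, the wave operators exist for every bounded $V_0$ as soon as $\rho>1$. He conjectured that they do not, and that even the a.c.\ spectrum is unstable. In the opposite direction, A.~Kiselev, Y.~Last and B.~Simon \cite{KLS} conjectured that for $N=1$ the a.c.\ spectrum is preserved by $L_2$ perturbations for every $V_0$. Stability results for some classes of backgrounds and perturbations are given in \cite{BL}, \cite{Den}. To our knowledge, both questions have remained open.

\subsection{Perturbations beyond the trace class}
In the present paper we answer both questions. Throughout, $w\ge0$ is a bounded nonincreasing function on $[0,\infty)$. Our main result, Theorem \ref{main}, states that for $N\ge2$ the a.c.\ spectrum is stable for all bounded $V_0$ and all $V$ with $|V(X)|\le w(|X|)$ \emph{if and only if}
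\begin{equation}\label{test}
\int_0^\infty w(r)r^{N-1}\,dr<\infty.
\end{equation}
The same criterion holds for the existence of wave operators. In particular, Yafaev's conjecture is true for every $\rho\le N$ in \eqref{decay}.

For $N=1$ we show in Theorem \ref{oneD} that the whole a.c.\ spectrum can be destroyed as soon as $rw(r)$ is unbounded. So the conjecture in \cite{KLS} fails, even for $V\in\bigcap_{p>1}L_p$. Together these results give a Weyl--von Neumann--Kuroda theorem within the class of Schr\"odinger operators, Theorem \ref{ideal}. Corollary \ref{singular} carries the counterexamples over to the singular perturbations considered in \cite{Roz}.

We place many identical weak scatterers along a one-dimensional channel. Each of them reflects strongly only on a small set of energies. Since this set is the same for all copies, most energies still pass. The perturbation detunes the copies, and then they block different energies. For $N\ge2$ a scatterer is a resonator of diameter $L$. Its levels are about $L^{-N}$ apart, so a potential of size $L^{-N}$ detunes it. This is where the exponent $N$ comes from.

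Several ingredients are borrowed. Averaging over the phases between remote scatterers goes back to D.~Pearson \cite{Pea}. Spectral gaps moved by a slowly varying potential were used to remove a.c.\ spectrum by Y.~Last and M.~Lukic \cite{LL}. An a.c.\ channel which fills a large volume appears in the spiral example of \cite{KL}. Reflection by a weakly coupled level is Fano's effect \cite{Fano}. We also use the commutation method \cite{Dei} and the semicontinuity of spectral measures, as in \cite{SimW}.

Section \ref{S2} reduces the theorems to a statement about compactly supported potentials. It is verified for $N=1$ in Section \ref{S3}, and for $N\ge2$ in Sections \ref{S4} and \ref{S5}. Section \ref{S6} returns to the operator \eqref{Rm}.

\section{The abstract scheme and related spectral properties}\label{S2}
We write $|S|$ for the Lebesgue measure of a set, $1_S$ for its indicator, $B_R$ for the ball $\{|X|<R\}$, and $\Box$ for a unit cube. The spectral measure of $\Hb$ is $\mathsf E_{\Hb}$, and $\SF_p$ are the Schatten classes. Positive constants $c,C$ may change from line to line.

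\subsection{Local spectral estimates}
Let $\Hb=-\Delta+U$, with $U\ge-C_0$ locally bounded. Its heat kernel is at most $e^{C_0t}$ times the free one. Therefore, uniformly in $\Box$,
\begin{equation}\label{HS}
\|\mathsf E_{\Hb}(-\infty,b)1_\Box\|_{\SF_2}\le C(b,C_0).
\end{equation}
The following fact is standard; compare \cite[Sect.~3]{AENSS}.

\begin{lem}\label{weak}
Let $\Hb$ be self-adjoint, $J$ a bounded interval, $\|B\|\le1$, and $\|\mathsf E_{\Hb}(-\infty,\sup J+1)B\|_{\SF_2}^2\le\varkappa$. Then for all $T>0$
\[
|\{\lambda\in J:\|B^*(\Hb-\lambda-i0)^{-1}B\|>T\}|\le C(\varkappa+|J|)/T.
\]
\end{lem}
\begin{proof}
The spectrum above $\sup J+1$ contributes an operator of norm at most $1$. The rest is the Cauchy transform of a measure with values in the Hilbert space $\SF_2$ and total variation at most $\varkappa$. The weak type $(1,1)$ inequality for the Hilbert transform holds for such measures.
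\end{proof}

\subsection{Products with random phases}
\begin{lem}\label{phases}
Let $r_n\in[0,1]$ be finitely many numbers, and set
\[
t_n=(1-r_n^2)^{1/2},\qquad \tau_n=\frac{t_n}{|1-r_ne^{i\theta_n}|},\qquad \Pi=\prod\tau_n .
\]
Suppose that, conditionally on the past, $\theta_n$ modulo $2\pi$ has a density between $(1-\e_n)/2\pi$ and $(1+\e_n)/2\pi$, where $\e=\sum\e_n\le1$. Then
\begin{equation}\label{moments}
\EE\,\Pi\le3\exp\Big(-\frac14\sum r_n^2\Big),\qquad
\EE(\Pi-1)^2\le2\min\Big(1,\sum r_n^2\Big)+4\e .
\end{equation}
\end{lem}
\begin{proof}
Let $\theta$ be uniformly distributed. Since $\tau^2$ is the Poisson kernel, $\EE\tau^2\le1$. The mean of $|1-re^{i\theta}|^{-1}$ equals $\sum c_j^2r^{2j}$, where $(1-z)^{-1/2}=\sum c_jz^j$. Comparing the ratios of consecutive coefficients, we see that this sum lies between $1$ and $(1-r^2)^{-1/4}$. So $t\le\EE\tau\le t^{1/2}$. Successive conditioning now gives
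\[
\EE\,\Pi^2\le e^\e,\qquad (1-\e)\prod t_n\le\EE\,\Pi\le e^{\e}\prod t_n^{1/2},
\]
and \eqref{moments} follows.
\end{proof}

\subsection{The waveguide and its scattering solutions}
Write $X=(x,y)\in\R\times\R^{N-1}$, and set
\[
W(y)=\sum_{i=1}^{N-1}\Big(1-\frac2{\cosh^{2}y_i}\Big),\quad
\phi(y)=\prod_{i=1}^{N-1}\frac1{\sqrt2\cosh y_i},\quad \Hb_*=-\Delta+W.
\]
The operator $-\Delta_y+W$ has the simple eigenvalue $0$, with normalized eigenfunction $\phi$. The rest of its spectrum is $[1,\infty)$. Accordingly, we split a function as $u=u^0(x)\phi(y)+u^\perp$ and call $u^0$ its \emph{channel part}. For $N=1$ we understand that $W=0$, $\phi=1$, $u^\perp=0$. Put $I_*=(0,1)$ for $N\ge2$, and $I_*=(0,\infty)$ for $N=1$.

Let $E=k^2\in I_*$, $k>0$. The operator $(\Hb_*-E-i0)^{-1}$ acts on the two parts by convolution in $x$ with, respectively,
\begin{equation}\label{free}
\frac i{2k}e^{ik|x|}\quad\text{and}\quad\frac12Z^{-1}e^{-Z|x|},\qquad Z=(-\Delta_y+W-E)^{1/2}.
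\end{equation}
Here $Z$ is positive definite on the orthogonal complement of $\phi$.

Let $Q$ be a real compactly supported potential with $|Q|\le C_*$, and put $\Hb_Q=\Hb_*+Q$. The constant $C_*$ depends only on $N$ and will be fixed later. By the analytic Fredholm theorem, for $E$ outside a discrete subset of $I_*$ the equations
\[
u_\pm=e^{\pm ikx}\phi-(\Hb_*-E-i0)^{-1}Qu_\pm
\]
have unique solutions, which are meromorphic in $E$. The singular spectrum of $\Hb_Q$ in $I_*$ lies in this discrete set. By Stone's formula, the spectral measure of a real compactly supported $f\in L_2$ has density $(4\pi k)^{-1}\sum_\pm|\int fu_\pm|^2$. Hence \eqref{HS} and interior elliptic estimates give, for a compact $I\subset I_*$,
\begin{equation}\label{local}
\int_I\|u_\pm\|^2_{H^2(\Box)}\,dE\le C,\qquad\text{uniformly in $Q$ and $\Box$.}
\end{equation}
The channel part of $u_+$ equals $e^{ikx}+re^{-ikx}$ to the left of the support of $Q$, and $te^{ikx}$ to the right of it. This defines the reflection and transmission coefficients of $Q$. They satisfy $|r|^2+|t|^2=1$.

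We call $Q$ \emph{admissible} if, in addition, it is even in $x$. A \emph{test function} is a real compactly supported $f\in L_2$ which is even or odd in $x$. For such $Q$ and $f$, let $u=u_-\pm u_+$ be the solution having the parity of $f$. For large $x$ its channel part is $e^{-ikx}+\varrho e^{ikx}$, with $|\varrho|=1$. The square root of the spectral density of $f$ is
\begin{equation}\label{a}
a_Q(f;E)=(8\pi k)^{-1/2}\Big|\int fu\Big|,\qquad\text{and}\qquad\int_{I_*}a_Q(f;E)^2\,dE\le\|f\|^2 .
\end{equation}
By meromorphy, $a_Q(f;\cdot)$ is either identically zero or positive almost everywhere.

\subsection{Passing to the limit}
Our examples are built in steps. Each step is an application of the following property of the majorant $w$.

\medskip
\noindent\textbf{(S)} \emph{Let $Q,Q'$ be admissible, let $I\subset I_*$ be a compact interval, let $f_1,\dots,f_n$ be test functions, and let $R,\e>0$. Then there are admissible potentials $D$ and $D+V$, vanishing in $B_R$, such that $0\le V(X)\le w(|X|)$ and, for all $i\le n$,}
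\begin{equation}\label{S}
\int_I|a_{Q+D}(f_i)-a_Q(f_i)|\,dE<\e,\qquad\int_Ia_{Q'+D+V}(f_i)\,dE<\e .
\end{equation}

We always take $R$ so large that $B_R$ contains the supports of $Q$, $Q'$ and $f_i$.

\begin{proposition}\label{limit}
Suppose that \textbf{\emph{(S)}} holds. Then there are a bounded $V_0$ and a potential $V$, both even in $x$, with $0\le V(X)\le w(|X|)$, having the following properties.
\begin{enumerate}
\item Some spectral measure of $\Ab_0$ has an a.c.\ part whose density is positive almost everywhere on $I_*$.
\item The operator $\Ab$ has no a.c.\ spectrum in $I_*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take compact intervals $I_n$ increasing to $I_*$, and test functions $f_1,f_2,\dots$ with dense span. Let $f_1$ be odd in $x$, with $a_0(f_1)\not\equiv0$. Starting from $Q_0=Q_0'=0$, we use \textbf{(S)} to define $Q_n=Q_{n-1}+D_n$ and $Q_n'=Q_{n-1}'+D_n+V_n$.

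Suppose that $a_{Q_{n-1}}(f_1)>0$ almost everywhere. If $\e$ is small enough, then
\begin{equation}\label{keep}
a_{Q_n}(f_1)\ge(1-2^{-n})a_{Q_{n-1}}(f_1)
\end{equation}
on $I_n$, outside a set of measure $2^{-n}|I_1|$. In particular, $a_{Q_n}(f_1)>0$ almost everywhere. For small $\e$ there is also an open set $O_n$, with $|O_n|<2^{-n}$, which contains the exceptional points of $\Hb_{Q'_n}$ in $I_n$ and satisfies
\begin{equation}\label{conc}
\|\mathsf E_{\Hb_{Q_n'}}(I_n\setminus O_n)f_i\|^2<2^{-n},\qquad i\le n.
\end{equation}

Uniformly bounded potentials which converge pointwise give strong resolvent convergence, hence weak convergence of spectral measures. The set $I_n\setminus O_n$ is closed. So there is $R_n$ such that \eqref{conc} remains true for every potential which is bounded by $C_*$ and equals $Q_n'$ in $B_{R_n}$. We perform all later steps with $R\ge R_n+n$.

Set $V_0=W+\sum D_n$ and $V=\sum V_n$. By \eqref{keep} and the Borel--Cantelli lemma, $\liminf a_{Q_n}(f_1)>0$ almost everywhere on $I_*$. By weak convergence and Fatou's lemma, the spectral measure of $f_1$ for $\Ab_0$ majorizes $\liminf a_{Q_n}(f_1)^2\,dE$. This proves (1).

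Inequality \eqref{conc} holds for $\Ab$, for every $n$. So on $I_*$ the spectral measure of each $f_i$ is carried by $\bigcup_{n\ge l}O_n$, for every $l$. It is therefore singular.
\end{proof}

\section{The one-dimensional Schr\"odinger operator}\label{S3}
Here $\Hb_*=-d^2/dx^2$, and we take $C_*=1$. We represent a real solution by the vector $\mathbf u=(u,u'/k)$. Where the potential vanishes, this vector rotates with angular velocity $k$.

Add to $Q$ a potential $D$ supported beyond $Q$ and $f$, and let $\mathbf T$ be the transfer matrix across the right half of $D$. By \eqref{a}, $a_Q(f)$ is then multiplied by $|\mathbf u|/|\mathbf T\mathbf u|$. The singular numbers of $\mathbf T$ are $(1\pm|r|)/|t|$, where $r,t$ are the scattering coefficients of this half. So the factor equals
\begin{equation}\label{factor}
\frac{|t|}{\big|1-|r|e^{i\theta}\big|},
\end{equation}
where $\theta$ is twice the polar angle of $\mathbf u$, up to an additive constant.

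\begin{thm}\label{oneD}
Let $N=1$ and $\sup_r rw(r)=\infty$. Then there are a bounded $V_0\ge0$ tending to zero at infinity, and $V$ with $0\le V(x)\le w(|x|)$, such that the a.c.\ spectrum of $\Ab_0$ is $[0,\infty)$ and the spectrum of $\Ab$ is purely singular. The same holds on the half-line with the Dirichlet condition.
\end{thm}
\begin{proof}
We verify \textbf{(S)}. For $x>0$ put
\[
D=\delta\sum_{m=1}^M1_{[mp,\,mp+1]},\qquad V=\sum_{m=2}^M\frac{\sigma_m}p\,1_{((m-1)p+1,\,mp)},
\]
and extend both functions evenly. The numbers $\sigma_m$ are independent and uniformly distributed in $[0,\Omega]$. We choose $\delta$, $M$, $\Omega$, $p$, in this order.

The transfer matrix $\mathbf P\in SL_2(\R)$ over one period of $D$ differs from the rotation by the angle $kp$ by $O(\delta)$, uniformly in $p$ and $E\in I$. Suppose that $|\sin kp|\ge\sqrt\delta$. Then the eigenvalues of this rotation are at least $2\sqrt\delta$ apart. For small $\delta$, the eigenvalues of $\mathbf P$ are therefore nonreal, hence unimodular, and its eigenvectors are $O(\sqrt\delta)$-close to those of the rotation. Thus $\|\mathbf P^{\pm M}\|\le1+C\sqrt\delta$ for \emph{all} $M$.

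For $p\ge1$, the remaining energies in $I$ form a set of measure $O(\sqrt\delta)$. On this set we use the $L_2$ bound in \eqref{a}. We obtain
\[
\int_I|a_{Q+D}(f_i)-a_Q(f_i)|\,dE\le C\delta^{1/4}\|f_i\|.
\]
We fix $\delta$ so small that the first inequality in \eqref{S} holds.

Now consider $D+V$. Let $r(E)$ be the reflection coefficient of the single barrier $\delta1_{[0,1]}$. It is nonzero almost everywhere. As $p\to\infty$, the transfer matrix across the interval carrying $\sigma_m/p$ equals the rotation by
\[
k(p-1)-\frac{\sigma_m}{2k},
\]
up to an error $o(1)$ which is uniform in $E\in I$ and $\sigma_m\in[0,\Omega]$. So $a_{Q'+D+V}(f_i)/a_{Q'}(f_i)$ is, up to $o(1)$, a product of $M$ factors \eqref{factor}. The first factor is bounded. In each of the others, the phase has conditional density $(1+O(1/\Omega))/2\pi$ modulo $2\pi$. For $\Omega$ much larger than $M$, Lemma \ref{phases} gives
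\[
\EE\int_Ia_{Q'+D+V}(f_i)\,dE\le C\int_Ie^{-(M-1)|r(E)|^2/4}a_{Q'}(f_i)\,dE+o(1).
\]
The integral on the right tends to zero as $M\to\infty$. Hence, for large $M$, $\Omega$ and $p$, some choice of the $\sigma_m$ satisfies the second inequality in \eqref{S} for all $i$.

Since $rw(r)$ is unbounded, we can take $p>R$ as large as we wish with $\Omega/p\le w(Mp)$. Then $V(x)\le w(|x|)$, and \textbf{(S)} is proved.

Now apply Proposition \ref{limit}, letting $\delta\to0$ along the steps. Both operators are nonnegative, so there is no spectrum below $0$. The half-line operators are their restrictions to odd functions, and $f_1$ was chosen odd.
\end{proof}

For $w(r)=(1+r)^{-1}\log(e+r)$ the perturbation belongs to $L_p$ for every $p>1$. The case $p=2$ disproves the conjecture in \cite{KLS}.

\section{A waveguide with a resonator}\label{S4}
From now on $N\ge2$, and a compact interval $I\subset(0,1)$ is fixed. Constants may depend on $I$, except for $C_*$. We use the Wronskian
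\[
[u,v](x)=\int(u\,\partial_xv-v\,\partial_xu)\,dy .
\]
It is the sum of the contributions of the channel parts and of the orthogonal parts.

\subsection{Adding a remote scatterer}
Let $|D|\le C_*$, let $D$ vanish outside the cube $[-\ell,\ell]^N$, and let $r,t$ be its scattering coefficients. Put $D^\xi=D(x-\xi,y)+D(-x-\xi,y)$. The next lemma is the analog of \eqref{factor}.

\begin{lem}\label{remote}
Let $Q$ be admissible and $f$ a test function. Suppose that $N\ell\le\xi\le\ell^2$, and that $Q$ and $f$ are supported in $B_{2\xi}\cap\{|x|\le\xi-3\ell\}$. Then for $E\in I$, outside a set of measure $C/\ell$,
\begin{equation}\label{rec}
|1-\varrho re^{2ik\xi}|\;a_{Q+D^\xi}(f)=|t|\,a_Q(f)+O(e^{-c\ell}).
\end{equation}
Here $\varrho$ corresponds to $Q$. The constants depend only on $I$, $N$ and $\|f\|$.
\end{lem}
\begin{proof}
Let $u$ and $\tilde u$ be the solutions with the parity of $f$ for $Q$ and $Q+D^\xi$. Let $v$ be the solution $u_+$ for the potential $D(x-\xi,y)$ alone. Let $z=(\Hb_Q-E-i0)^{-1}f$.

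By \eqref{local}, \eqref{HS} and Lemma \ref{weak}, outside a set of energies of measure $C/\ell$ these four functions have norms at most $C\ell^C$ in $L_2(B_{2\xi})$. The section $x_*=\xi-2\ell$ is at distance at least $\ell$ from all the supports. By \eqref{free}, on this section the orthogonal parts of the four functions and their $x$-derivatives are $O(e^{-c\ell})$ in $L_2(dy)$. Near $x_*$ the channel parts are
\begin{align*}
u^0&=e^{-ikx}+\varrho e^{ikx},&\tilde u^0&=\alpha e^{-ikx}+\beta e^{ikx},\\
v^0&=e^{ikx}+re^{2ik\xi}e^{-ikx},&z^0&=\frac i{4k}\Big(\int fu\Big)e^{ikx},
\end{align*}
with some $\alpha,\beta$.

We apply Green's formula three times. The function $[\tilde u,u]$ is odd and constant for $|x|\le x_*$, so it vanishes there. The function $[\tilde u,v]$ is constant for $x\ge x_*$ and equals $2ikt$ at $+\infty$. Finally, $\int f\tilde u=-2[\tilde u,z](x_*)$. Up to errors $O(e^{-c\ell})$, these identities read
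\[
\beta=\varrho\alpha,\qquad\alpha-\beta re^{2ik\xi}=t,\qquad\int f\tilde u=\alpha\int fu .
\]
They imply \eqref{rec}.
\end{proof}

\subsection{The spectrum of the resonator}
We need a resonator which contains the waveguide and has well separated levels. We obtain it by adding one bound state to a harmonic oscillator.

For $0<\omega\le1/2$ let $\chi''=(1+\omega^2y^2)\chi$ on $\R$, with $\chi(0)=1$, $\chi'(0)=0$. Put $\zeta=\chi'/\chi$ and $\mathsf d=-\partial_y+\zeta$. Then
\[
\mathsf d^*\mathsf d=-\partial_y^2+1+\omega^2y^2,\qquad
\mathsf d\mathsf d^*=-\partial_y^2+W_\omega,\qquad W_\omega=1+\omega^2y^2-2\zeta'.
\]
Write $m=(1+\omega^2y^2)^{1/2}$. For $y\ge0$, the functions $m-1/m$ and $m$ are a subsolution and a supersolution of the equation $\zeta'+\zeta^2=m^2$. Hence $0\le\zeta'\le2$. Comparison also gives $\cosh y\le\chi(y)\le\cosh(y\,m(y))$.

The operator $\mathsf d\mathsf d^*$ has the eigenvalue $0$, with a normalized eigenfunction $\phi_\omega$ proportional to $1/\chi$. By the last inequality,
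\begin{equation}\label{phiclose}
|\phi_\omega(y)-(\sqrt2\cosh y)^{-1}|\le C\omega^2e^{-|y|/2}.
\end{equation}
Its other eigenvalues are $\lambda_n=1+(2n+1)\omega$, $n\ge0$. Their normalized eigenfunctions are $\psi_n=\lambda_n^{-1/2}\mathsf dh_n$, where $h_n$ are the normalized Hermite eigenfunctions of $\mathsf d^*\mathsf d$. We call these the \emph{excited} states. The parity of $\psi_n$ is opposite to that of $h_n$, and
\[
\psi_n(0)=-\lambda_n^{-1/2}h_n'(0),\qquad\psi_n'(0)=\lambda_n^{1/2}h_n(0).
\]
The known values of Hermite functions at the origin give, for $n\asymp1/\omega$,
\begin{equation}\label{origin}
|h_n(0)|+|h_n'(0)|\asymp|\psi_n(0)|+|\psi_n'(0)|\asymp\omega^{1/2}.
\end{equation}

Let $L$ be large, and let $\omega_j=2^{j/N}/L$ for $j=0,\dots,N-1$. Define
\[
U(x)=\omega_0^2x^2-N-2,\quad W^L(y)=\sum_{j=1}^{N-1}W_{\omega_j}(y_j),\quad\Kb=-\Delta+U+W^L .
\]
Put $\phi^L(y)=\prod_j\phi_{\omega_j}(y_j)$. Let $P$ be the orthogonal projection onto the functions which are orthogonal to $\phi^L$ for each $x$. It commutes with $\Kb$.

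The waveguide will be coupled to the resonator by the potential
\[
gq,\qquad q(X)=y_11_{[-\epsilon_0,\epsilon_0]^N}(X),\qquad 0<g\le1 .
\]
The small number $\epsilon_0\in(0,1)$ is fixed below. Since $q$ is odd in $y_1$, we have $(1-P)q(1-P)=0$. With $\Box_0=[-1,1]^N$, set
\[
\hb_g=(\Kb+gPqP)|_{\operatorname{Ran}P},\qquad\Gb_g(\lambda)=1_{\Box_0}(\hb_g-\lambda)^{-1}P1_{\Box_0}.
\]

\begin{lem}\label{levels}
\emph{(1)} Uniformly in $L$ and $g\in[0,1]$,
\begin{equation}\label{weakG}
|\{\lambda\in[-3,1]:\|\Gb_g(\lambda)\|>T\}|\le C/T .
\end{equation}
\emph{(2)} There is a set $\Ec\subset[-3/2,-1]$ of at least $cL^N$ points, at mutual distances at least $c_1L^{-N}$, with the following property. Let $\kappa\ge\kappa_0$, $g\le g_0(\kappa)$, $\lambda_*\in\Ec$, and $\lambda-\lambda_*\in[\kappa,\kappa+1]\,g^2L^{-N}$. Then
\begin{equation}\label{BW}
g^2\Gb_g(\lambda)=-\vartheta\,(\cdot,\psi)\psi+O(g),\qquad\vartheta\asymp1/\kappa .
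\end{equation}
Here $\psi$ is a real function on $\Box_0$, and $\psi(X)=\gamma y_1(1+O(|X|^2))$ with $|\gamma|\asymp1$.

The constants do not depend on $\epsilon_0$.
\end{lem}
\begin{proof}
(1) The potential of $\Kb$ is bounded below uniformly in $L$. So, for large $b$, the kernel of $(\Kb+b)^{-1}$ is dominated by that of a free resolvent. The operators $P$ and $PqP$ are uniformly bounded in all $L_p$. By the Neumann series, $(\Kb+gPqP+b)^{-1}$ maps $L_p$ to $L_{\tilde p}$ whenever $0\le1/p-1/\tilde p\le1/N$. Hence a power of this operator maps $L_2$ to $L_\infty$. This gives $\|\mathsf E_{\hb_g}(-\infty,2)P1_{\Box_0}\|_{\SF_2}\le C$, and Lemma \ref{weak} applies.

(2) The eigenvalues of $\Kb$ for which all the $y$-factors are excited equal
\begin{equation}\label{eig}
-3+\sum_{j=0}^{N-1}(2n_j+1)\omega_j .
\end{equation}
For a nonzero integer vector $(m_j)$, the norm of the algebraic integer $\sum m_j2^{j/N}$ is a nonzero integer. Therefore $|\sum m_j2^{j/N}|\ge c(\max|m_j|)^{1-N}$. It follows that the numbers \eqref{eig} lying below $2$ are at least $2c_1L^{-N}$ apart. The remaining eigenvalues of $\Kb$ below $2$ number only $O(L^{N-1})$.

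Select the indices for which $(2n_j+1)\omega_j\in[\frac3{2N},\frac2N]$ for all $j$, and for which the eigenfunction is odd in $y_1$ and even in the other variables. This gives at least $cL^N$ eigenvalues $\lambda_*$ of $\hb_0$ in $[-3/2,-1]$. After discarding $O(L^{N-1})$ of them, we may suppose that each is simple, and that no other eigenvalue lies within distance $c_1L^{-N}$ of it.

Let $\psi$ be $L^{N/2}$ times the normalized eigenfunction, restricted to $\Box_0$. Each of its factors solves an ordinary differential equation with uniformly bounded coefficients on $[-1,1]$. Together with \eqref{origin}, this gives the stated form of $\psi$.

Apply \eqref{weakG} with $g=0$ and a large constant $T$. For at least half of the selected $\lambda_*$ we find points $\lambda_\pm$ such that
\[
\pm(\lambda_\pm-\lambda_*)\in[c_1/4,c_1/2]\,L^{-N},\qquad\|\Gb_0(\lambda_\pm)\|\le T.
\]
These $\lambda_*$ form the set $\Ec$. The self-adjoint operator function
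\[
\mathbf F(\lambda)=\Gb_0(\lambda)-\frac{(\cdot,\psi)\psi}{L^N(\lambda_*-\lambda)}
\]
is nondecreasing on $[\lambda_-,\lambda_+]$ and bounded at the endpoints. So $\|\mathbf F\|\le C$ on this whole interval.

The resolvent identity gives $\Gb_g=(1+g\Gb_0q)^{-1}\Gb_0$. Put $\tilde\psi=(1+g\mathbf Fq)^{-1}\psi=\psi+O(g)$. By the formula for rank one perturbations,
\[
\Gb_g(\lambda)=(1+g\mathbf Fq)^{-1}\mathbf F+\frac{(\cdot,\tilde\psi)\tilde\psi}{L^N(\lambda_*-\lambda)+g(q\tilde\psi,\psi)} .
\]
By parity, $(q\psi,\psi)=0$. So the denominator equals $-g^2(\kappa+O(1))$, and \eqref{BW} follows.
\end{proof}

\subsection{The reflection coefficient}
We now cut the resonator off and make its depth adjustable. Fix $\delta\in(0,1/10)$ with $\sup I\le1-3\delta$. Fix a smooth function $\Theta$ such that $0\le\Theta'\le2$, $\Theta(z)=z$ for $z\le-\delta$, and $\Theta(z)=0$ for $z\ge0$. For $s\in[0,3]$ put
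\[
U_s(x)=\Theta(U(x)+s),\qquad\ell=6NL,\qquad D_s=1_{[-\ell,\ell]^N}\,(U_s+W^L-W+gq).
\]
The function $U_s$ is supported in $(-\ell,\ell)$, and the potential of $\Kb$ exceeds $2$ outside $[-\ell/2,\ell/2]^N$. Moreover,
\begin{equation}\label{Ds}
|D_s|\le C_*,\qquad0\le\partial_sD_s\le2,
\end{equation}
where $C_*$ depends only on $N$. This fixes $C_*$.

\begin{lem}\label{reflection}
One can choose $\epsilon_0$, $\kappa$ and $g_0$ so that the following holds for $0<g\le g_0$ and large $L$. Let $r_s(E)$ be the reflection coefficient of $D_s$, and let
\[
\Bc=\Ec+[\kappa,\kappa+1]\,g^2L^{-N}.
\]
There are functions $\eta_s\ge0$ with $\int_I\eta_s\,dE\le C/L$ such that, for almost all $E\in I$,
\begin{align}
|r_s(E)|&\le Cg^2\|\Gb_g(E-s)\|+\eta_s(E),\label{upper}\\
|r_s(E)|&\ge c_2-\eta_s(E)\qquad\text{if }E-s\in\Bc .\label{lower}
\end{align}
Here $c_2>0$, and all constants are independent of $L$, $g$ and $s$.
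\end{lem}
\begin{proof}
We first solve a model problem, in which the channel sees the potential $U_s$ and the orthogonal part sees $U+s$. Then we compare its solution with the true one.

\emph{Step 1: the channel equation.} Let $e_+$ solve $-e''+U_se=Ee$ and equal $e^{ikx}$ for large $x$. Put $e_-(x)=e_+(-x)$. We have $E-U_s\ge c$ and $\int(|U_s'|^2+|U_s''|)\,dx\le C/L$. So the Liouville--Green approximation gives $|e_\pm|\asymp1$ and $|e_\pm'|\le C$. It also shows that, for large negative $x$,
\[
e_+=\alpha e^{ikx}+O(1/L)\,e^{-ikx},\qquad|\alpha|=1+O(1/L).
\]
The outgoing resolvent $G$ has the bounded kernel $\mathsf w^{-1}e_+(\max(x,x'))\,e_-(\min(x,x'))$, where $|\mathsf w|\asymp1$.

\emph{Step 2: the model.} Let $\mathbf C\varphi=q\varphi\phi^L$, for functions $\varphi(x)$. The range of $\mathbf C$ lies in $\operatorname{Ran}P$. Put $\Sigma=g^2\mathbf C^*\Gb_g(E-s)\mathbf C$. If $g^2\|\Gb_g(E-s)\|$ exceeds a small constant $c_3$, then \eqref{upper} is trivial, since $|r_s|\le1$. Otherwise the equation $\varphi=e_++G\Sigma\varphi$ has a bounded solution $\varphi=e_++O(\|\Sigma\|)$. Set
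\[
\Psi=\varphi\phi^L+\Psi',\qquad\Psi'=-g(\hb_g+s-E)^{-1}\mathbf C\varphi .
\]
For $x\ge\ell$ the function $\varphi$ is a multiple of $e^{ikx}$. For $x\le-\ell$ it equals $\alpha(e^{ikx}+\tilde re^{-ikx})$, where
\begin{equation}\label{born}
|\tilde r|=\Big|\mathsf w^{-1}\int e_+\Sigma e_+\,dx\Big|+O(\|\Sigma\|^2+L^{-1}).
\end{equation}
Thus $\tilde r$ satisfies \eqref{upper}, with $C/L$ in place of $\eta_s$.

Now let $E-s\in\Bc$. By \eqref{BW}, $g^2\|\Gb_g\|\le C(1/\kappa+g)$ and
\[
\int e_+\Sigma e_+\,dx=-\vartheta\Big(\int q\,\psi\,e_+\phi^L\,dX\Big)^2+O(g).
\]
On the support of $q$,
\[
q\,\psi\,e_+\phi^L=\gamma\,e_+(0)\phi^L(0)\,y_1^2\,(1+O(\epsilon_0)).
\]
We fix $\epsilon_0$ so small that the modulus of the integral of this function is bounded below. Then \eqref{born} gives $|\tilde r|\ge c/\kappa-C(\kappa^{-2}+g+L^{-1})$. We fix $\kappa$ large and then $g_0$ small. This ensures that $g^2\|\Gb_g\|\le c_3$ and $|\tilde r|\ge c_2$ for $E-s\in\Bc$.

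\emph{Step 3: the residual.} The operator $\hb_g$ has $O(L^N)$ eigenvalues below $2$. So, outside a set of energies of measure $C/L$, we have $\|\Psi'\|\le CL^{N+1}$. We set $\eta_s=1$ on the exceptional set.

The function $\Psi'$ solves $(\Kb+s-E)\Psi'=-gPq\Psi$. The right-hand side is supported in $|x|\le1$ and decays exponentially in $y$. We use Agmon's estimates \cite{Ag2} in two ways. First, the potential of $\Kb+s-E$ exceeds $1$ outside $[-\ell/2,\ell/2]^N$. So $\Psi'$ decays exponentially with the distance from this cube. Second, on $\operatorname{Ran}P$,
\[
\Kb+s-E\ge-\partial_x^2+U+s+3\delta ,
\]
and weights depending only on $x$ commute with $P$. So $\Psi'$ also decays exponentially with the distance from the slab $\{U+s\le-2\delta\}$. This slab contains the support of $q$, and its distance from $\{U+s\ge-\delta\}$ is at least $cL$.

Consider $F=(\Hb_{D_s}-E)\Psi$ in the slab $|x|\le\ell$. Inside $[-\ell,\ell]^N$, the equations for $\varphi$ and $\Psi'$ give $F=(U_s-U-s)\Psi'$, which vanishes where $U+s\le-\delta$. Outside this cube, $|F|\le C(1+|X|^2)(|\varphi\phi^L|+|\Psi'|)$. Therefore, for some $c>0$,
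\[
\|e^{c|y|}F\|_{L_2(|x|\le\ell)}\le Ce^{-cL}.
\]
The same bound holds for $\Psi'$ and $\partial_x\Psi'$ on the sections $x=\pm\ell$.

\emph{Step 4: comparison.} Apply Green's formula in the slab $|x|\le\ell$ to $\Psi$ and the true solution $u_+$ for $D_s$. On the boundary sections write
\[
\Psi=\varphi\phi+\varphi(\phi^L-\phi)+\Psi'.
\]
The Wronskian $[\varphi\phi,u_+]$ vanishes at $x=\ell$. At $x=-\ell$ its modulus is $2k|\alpha||r_s-\tilde r|$. The other terms are estimated by \eqref{phiclose} and Step 3. They are bounded by $\sum_\Box c_\Box\|u_+\|_{H^2(\Box)}$, with weights $c_\Box$ which do not depend on $E$ and satisfy $\sum c_\Box\le CL^{-2}$. By \eqref{local}, the integral of $|r_s-\tilde r|$ over the energies under consideration is $O(L^{-2})$. We take $\eta_s=|r_s-\tilde r|+C/L$ for these energies.
\end{proof}

\section{Instability of the absolutely continuous spectrum}\label{S5}
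We now arrange the resonators in groups of $M$ identical copies. In the estimates below, such a group blocks a set of energies of measure at most $C\sqrt M\,g^2$. After detuning, it blocks a set of measure at least $cMg^2$.

\begin{proposition}\label{step}
If $N\ge2$ and the integral \eqref{test} diverges, then \textbf{\emph{(S)}} holds.
\end{proposition}
\begin{proof}
We choose first a large integer $M$, and then a large integer $j_0$. The symbol $o(1)$ refers to $j_0\to\infty$ with $M$ fixed. The constants $c,C$ do not depend on $M$ or $j_0$.

\emph{Step 1: the parameters.} For $j\ge j_0$ put
\[
\ell_j=\frac{2^j}{100NM},\qquad L_j=\frac{\ell_j}{6N}.
\]
Since $w$ is monotone and \eqref{test} diverges, $\sum_jL_j^Nw(2^{j+1})=\infty$. So we can choose numbers $g_j\ge0$, only finitely many of them nonzero, such that
\begin{equation}\label{gj}
g_j^2\le\min\Big(g_0^2,\ \frac{c_1}{4M},\ \frac{L_j^Nw(2^{j+1})}{2M}\Big),\qquad\sum_{j\ge j_0}g_j^2=M^{-3/4}.
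\end{equation}
We discard the indices with $g_j=0$. Let $D_{j,s}$, $r_{j,s}$, $\Bc_j$, $\eta_{j,s}$, $\Gb_j$ be the objects of Section \ref{S4} for $L=L_j$ and $g=g_j$.

The group with index $j$ has a depth parameter $s_j\in[0,5/2]$. Its members are numbered by $m=1,\dots,M$, and they have centers and detunings
\[
\xi_{j,m}\in2^j+10m\ell_j+[0,\ell_j],\qquad v_{j,m}=mg_j^2L_j^{-N}.
\]
In the notation of Lemma \ref{remote}, set
\[
D=\sum_{j,m}(D_{j,s_j})^{\xi_{j,m}},\qquad D+V=\sum_{j,m}(D_{j,s_j+v_{j,m}})^{\xi_{j,m}} .
\]
The terms have disjoint supports. For large $j_0$ they vanish in $B_R$, and the group with index $j$ lies in $B_{2^{j+1}}$. On this group, \eqref{Ds} and \eqref{gj} give
\[
0\le V\le2Mg_j^2L_j^{-N}\le w(2^{j+1})\le w(|X|).
\]

\emph{Step 2: the depths.} Put
\[
S(E)=M\sum_j|r_{j,s_j}(E)|^2,\qquad S'(E)=\sum_{j,m}|r_{j,s_j+v_{j,m}}(E)|^2 .
\]
Inequality \eqref{weakG} implies that $\int_{-3}^1\min(1,A^2\|\Gb_j\|^2)\,d\lambda\le CA$ for every $A>0$. We use this with $A=C\sqrt M\,g_j^2$. By \eqref{upper}, for any choice of the $s_j$,
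\begin{equation}\label{Ssmall}
\int_I\min(1,S)\,dE\le C\sqrt M\sum_jg_j^2+CM\sum_jL_j^{-1}\le CM^{-1/4}+o(1).
\end{equation}

Now let the $s_j$ be independent and uniformly distributed in $[0,5/2]$. Since $Mg_j^2\le c_1/4$, the $M$ sets $\Bc_j+v_{j,m}$ are disjoint up to endpoints. Each has measure at least $cg_j^2$, and all lie in $E-[0,5/2]$ for every $E\in I$. So, for fixed $E$, the events
\[
E-s_j\in\bigcup_m(\Bc_j+v_{j,m})
\]
are independent, and the sum of their probabilities is at least $cM\sum g_j^2=cM^{1/4}$. Let $\nu(E)$ be the number of these events which occur.

If all the numbers $\eta_{j,s_j+v_{j,m}}(E)$ are less than $c_2/2$, then $S'\ge c_2^2\nu/4$, by \eqref{lower}. Hence in all cases
\[
e^{-S'/2}\le e^{-c\nu}+C\sum_{j,m}\eta_{j,s_j+v_{j,m}}.
\]
We take the expectation and integrate over $I$. It follows that the $s_j$ can be fixed so that
\begin{equation}\label{Sbig}
\int_Ie^{-S'/2}\,dE\le\exp(-cM^{1/4})+o(1).
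\end{equation}

\emph{Step 3: the positions.} Let the $\xi_{j,m}$ be independent and uniformly distributed in their intervals. We number the resonators by $n=1,2,\dots$ in the order of increasing distance, and add them one at a time. The argument is the same whether we build $Q+D$ from $Q$ or $Q'+D+V$ from $Q'$.

Fix a test function $f_i$, and let $a_n$ be the function \eqref{a} after $n$ additions. For large $j_0$, Lemma \ref{remote} applies to every addition. Put
\[
\tau_n=\frac{|t_n|}{|1-\varrho_{n-1}r_ne^{2ik\xi_n}|}.
\]
Here $r_n,t_n$ do not depend on the positions, and $\varrho_{n-1}$ depends only on the earlier ones. The phase $2k\xi_n$ modulo $2\pi$ has density $(1+O(1/\ell_n))/2\pi$, and $\sum_n\ell_n^{-1/2}=o(1)$. So Lemma \ref{phases} applies for each $E$.

The denominator of $\tau_n$ is less than $1/\ell_n$ with probability $O(1/\ell_n)$. By \eqref{rec}, therefore, $|a_n-\tau_na_{n-1}|\le C/\ell_n$ outside a set of measure $C/\ell_n$ in the product of $I$ and the probability space. The $L_2$ norm of $a_n-\tau_na_{n-1}$ on this product is bounded, by \eqref{a} and the conditional bound $\EE\tau_n^2\le2$. Hence
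\[
\EE\int_I|a_n-\tau_na_{n-1}|\,dE\le C\ell_n^{-1/2}.
\]
The conditional expectation of $\prod_{l>n}\tau_l$, given the first $n$ positions, is at most $3$. Summing the telescoping series, we obtain for the final function $a$ and for $\Pi=\prod\tau_n$
\[
\EE\int_I|a-\Pi a_0|\,dE=o(1).
\]

Finally, we use \eqref{moments}, the bound $\|a_0\|_{L_2(I)}\le\|f_i\|$, and \eqref{Ssmall}, \eqref{Sbig}. The Cauchy--Schwarz inequality gives
\begin{align*}
\EE\int_I|a_{Q+D}(f_i)-a_Q(f_i)|\,dE&\le CM^{-1/8}\|f_i\|+o(1),\\
\EE\int_Ia_{Q'+D+V}(f_i)\,dE&\le C\exp(-cM^{1/4})\|f_i\|+o(1).
\end{align*}
For large $M$ and then large $j_0$, the sum of these expectations over $i$ is less than $\e$. So some choice of the positions satisfies \eqref{S} for all $i$.
\end{proof}

\begin{thm}\label{main}
Let $N\ge2$, and let $w\ge0$ be bounded and nonincreasing.
\begin{enumerate}
\item If \eqref{test} holds, then the wave operators $W_\pm(\Ab,\Ab_0)$ exist and are complete for all bounded real $V_0$ and all real $V$ with $|V(X)|\le w(|X|)$.
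\item If \eqref{test} fails, then there are a bounded real $V_0$ and a potential $V$, with $0\le V(X)\le w(|X|)$, such that the a.c.\ spectrum of $\Ab_0$ contains $[0,1]$, while $\Ab$ has no a.c.\ spectrum in $(0,1)$. In particular, the wave operators $W_\pm(\Ab,\Ab_0)$ do not exist.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is classical. It follows from Lemma \ref{major} below, the Kato--Rosenblum theorem and the invariance principle. Part (2) follows from Propositions \ref{step} and \ref{limit}. If a wave operator existed, it would map the a.c.\ subspace of $\Ab_0$ for the interval $(0,1)$ isometrically into that of $\Ab$, which is trivial.
\end{proof}

\begin{rem}
For $N=1$, criterion \eqref{test} for the existence of wave operators is already visible for $V_0=0$. For the stability of the a.c.\ spectrum, Theorem \ref{oneD} leaves undecided the nonintegrable majorants $w(r)=O(1/r)$. We do not know the answer in this case.
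\end{rem}

\section{The difference of powers of resolvents}\label{S6}
\subsection{Operator ideals}
Fix an integer $m\ge1$ with $m>N/2-1$; for $N\le3$ one may take $m=1$. Let $\alpha_1\ge\alpha_2\ge\dots$ be the nonincreasing rearrangement of the norms $\|V\|_{L_\infty(\Box)}$, taken over the cubes of the unit lattice. We suppose that these norms tend to zero at infinity.

\begin{lem}\label{major}
The singular numbers of \eqref{Rm} satisfy $\sum_{j\le n}s_j(\Rb_m)\le C\sum_{j\le n}\alpha_j$ for all $n$.
\end{lem}
\begin{proof}
We have
\[
\Rb_m=\sum_{i=1}^m(\Ab+b)^{-i}V(\Ab_0+b)^{-(m+1-i)}.
\]
For bounded potentials, $1_\Box(\Ab+b)^{-i}$ belongs to $\SF_p$ uniformly in $\Box$, provided that $p\ge1$ and $p>N/(2i)$; see \cite[Sect.~B.9]{SimS}. The same holds for $\Ab_0$. Since $2(m+1)>N$, H\"older's inequality shows that the part of $V$ in one cube contributes at most $C\|V\|_{L_\infty(\Box)}$ to the trace norm. We apply this to the $n$ cubes with the largest norms. The remaining part of $V$ contributes an operator of norm at most $C\alpha_n$.
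\end{proof}

Let $\SF_\Phi$ be the ideal of compact operators defined by a symmetric norming function $\Phi$; see \cite[Ch.~III]{GK}. Examples are the classes $\SF_p$, $p>1$, and the Dixmier--Macaev ideal.

\begin{thm}\label{ideal}
Let $N\ge1$ and $\SF_\Phi\ne\SF_1$. Then there are bounded real potentials $V_0$ and $V\ge0$ such that $\Rb_m\in\SF_\Phi$, the a.c.\ spectrum of $\Ab_0$ contains $[0,1]$, and $\Ab$ has no a.c.\ spectrum in $(0,1)$.
\end{thm}
\begin{proof}
Let $\Phi_n$ be the value of $\Phi$ on the sequence consisting of $n$ ones followed by zeros. Since $\SF_\Phi\ne\SF_1$, we have $\Phi_n/n\to0$. Set
\[
w=\sum_{l\ge1}lR_l^{-N}1_{[0,R_l]},
\]
where the numbers $R_l\ge2^l$ increase rapidly. The ball of radius $R_l$ meets $O(R_l^N)$ lattice cubes. So we can choose the $R_l$ in such a way that $\Phi(\alpha)<\infty$ whenever $|V(X)|\le w(|X|)$. Then $\Rb_m\in\SF_\Phi$, by Lemma \ref{major} and the dominance property of $\Phi$.

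On the other hand, $R_l^Nw(R_l)\ge l$, and the integral \eqref{test} diverges. So Theorem \ref{oneD} applies if $N=1$, and Theorem \ref{main} applies if $N\ge2$.
\end{proof}

\subsection{Singular perturbations}
Let $\max(0,N-2)<d<N$. Let $\mu_0$ be a probability measure with compact support in the open unit cube, Ahlfors regular of dimension $d$. It may be, for example, the surface measure on a piece of a hyperplane, or a self-similar measure. These are the measures considered in \cite{Roz}.

\begin{cor}\label{singular}
In Theorems \ref{oneD} and \ref{main}(2), the potential $V$ can be replaced by a measure $\pi$ which is a locally finite sum of nonnegative multiples of scaled and translated copies of $\mu_0$. The measure $\pi$ has the same mass as $V\,dX$ in every cube of the unit lattice.
\end{cor}
\begin{proof}
Divide each lattice cube into finitely many dyadic cubes $\Lambda$, with sides $\rho_\Lambda$. In each $\Lambda$, replace $V\,dX$ by the scaled copy of $\mu_0$ having the same mass.

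A ball of radius $r\le1$ meets a bounded number of cubes with $\rho_\Lambda>r$. Each of them contributes at most $C\rho_\Lambda^N(r/\rho_\Lambda)^d\le Cr^d$ to its $\pi$-measure. The smaller cubes together contribute at most $Cr^N$. So every such ball has $\pi$-measure at most $Cr^d$, uniformly over the partitions. Therefore $\pi$ is a Kato class measure, and the form sum $\Ab_\pi=\Ab_0+\pi$ has form domain $H^1(\R^N)$.

Let $J$ be a bounded interval. The projection $\mathsf E_{\Ab_\pi}(J)$ maps $L_2$ boundedly to $L_\infty$, by the semigroup estimates in \cite{SV}. The Bessel potential of a bounded multiple of $\pi$ is H\"older continuous. Hence the equation shows that this projection maps $L_2$ boundedly to a H\"older space, with an exponent $\beta>0$ depending only on $d$ and $N$. The same is true for $\mathsf E_{\Ab}(J)$.

So evaluation at a point $X$, on the ranges of these two projections, is given by vectors $k_X^\pi$ and $k_X$ which are bounded and $\beta$-H\"older continuous in $X$. We have
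\[
\mathsf E_{\Ab_\pi}(J)(\Ab_\pi-\Ab)\mathsf E_{\Ab}(J)=\int(\cdot,k_X)k_X^\pi\,(\pi(dX)-V\,dX).
\]
The measure $\pi-V\,dX$ has zero mass on each $\Lambda$. So the trace norm of this operator is at most $C_J\sum_\Lambda\rho_\Lambda^\beta\int_\Lambda V\,dX$. We choose the partition so fine that the sum converges.

The two operators have the same form domain. By Birman's local trace class theorem \cite[Sect.~XI.3]{RS}, the a.c.\ parts of $\Ab_\pi$ and $\Ab$ are unitarily equivalent.
\end{proof}

\end{document}
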